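\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[margin=1.12in]{geometry}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
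\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\setlist{itemsep=3pt,topsep=5pt}

\title[Expanders and Property~(H)]{Expanders Are the Only Obstruction to Property (H)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a separable infinite-dimensional real Banach space has Kasparov--Yu's Property~(H) if and only if it does not weakly contain expanders. The same condition characterizes the separable metric spaces that coarsely embed into a Banach space with Property~(H). Hence the strong Novikov conjecture with coefficients holds for every countable group that does not weakly contain expanders.
\end{abstract}
\maketitle

\section{Introduction and main theorems}\label{sec:introduction}

Property~(H) is the hypothesis on the target space in a theorem of Kasparov and Yu \cite{KY}, which derives the strong Novikov conjecture with coefficients from a coarse embedding of the group into a Banach space. It asks for a uniformly continuous map into a Hilbert sphere that has degree one on an exhausting sequence of finite-dimensional spheres. This paper determines the Banach spaces that have the property and the metric spaces that coarsely embed into them.

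All Banach spaces are real. We write $B_E$ and $S_E$ for the closed unit ball and the unit sphere of a normed space $E$, and $B(y,R)$ for a closed ball in a metric space. Hilbert norms are written $\abs{\cdot}$. By a \emph{paving} we mean a strictly increasing sequence of oriented finite-dimensional subspaces, of dimension at least two, whose union is dense. A map $f$ between metric spaces is a \emph{uniform embedding} if it is injective and both $f$ and $f^{-1}$ are uniformly continuous. It is a \emph{coarse embedding} if $d(f(x),f(y))$ lies between two nondecreasing functions of $d(x,y)$ that tend to infinity.

\begin{definition}[Kasparov--Yu \cite{KY}]\label{def:KY}
Let $X$ be a separable infinite-dimensional Banach space. Suppose that $(V_n)$ is a paving of $X$, that $(H_n)$ is a paving of $\ell_2$ with $\dim H_n=\dim V_n$, and that $\psi:\bigcup_nS_{V_n}\to S_{\ell_2}$ is uniformly continuous and sends each $S_{V_n}$ into $S_{H_n}$. The space $X$ has \emph{Property~(H)} if these data can be chosen so that every restriction $S_{V_n}\to S_{H_n}$ has degree one. It has \emph{rational Property~(H)} if they can be chosen so that all these degrees are nonzero.
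\end{definition}

This is the degree formulation admitted in \cite[Definition~1.1]{KY}. We do not claim that the maps we construct are homeomorphisms.

The first examples were the spaces $\ell_p$ and the Schatten classes, $1\le p<\infty$ \cite{KY}, followed by the separable Banach lattices of finite cotype \cite{CW}. The most general sufficient condition known to us is due to Q.~Cheng, Y.~Wang and Y.~Zhang \cite{CWZ}: Property~(H) holds whenever $S_X$ uniformly embeds into a Hilbert space. In the other direction, L.~Cheng, Q.~Cheng and Y.~Wang \cite{CCW} showed that $c_0$ fails rational Property~(H). Independently, Braga, Gartland, Lancien, Motakis, Perneck\'a and Schlumprecht \cite{BGLMPS} showed this for every space into which a sequence of expanders embeds equi-coarsely.

We identify a finite graph $G$ with its vertex set. It is a \emph{$(D,h)$-expander} if its degrees are at most $D$ and at least $h\abs S$ edges leave every set $S$ with $\abs S\le\abs G/2$. The average over $v\in G$ is denoted by $\E_v$. For a map $a$ from $G$ to a normed space, put
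\[
\bar a=\E_va_v,\qquad \cE(a)=\frac1{\abs G}\sum_{\text{edges }\{v,w\}}\norm{a_v-a_w}^2 .
\]
We use the usual notion of a weakly embedded expander sequence; see \cite{AT1}.

\begin{definition}\label{def:weak}
A metric space $M$ \emph{weakly contains expanders} if, for some $D,h,r>0$, there are $(D,h)$-expanders $G_n$ and maps $f_n:G_n\to M$ such that $d(f_n(v),f_n(w))\le r$ for adjacent $v,w$ and
\[
\lim_{n\to\infty}\ \sup_{y\in M}\frac{\abs{f_n^{-1}(B(y,R))}}{\abs{G_n}}=0\qquad\text{for every }R>0 .
\]
\end{definition}

We prove two characterizations.

\begin{theoremA}\label{thm:A}
For a separable infinite-dimensional Banach space $X$, the following are equivalent.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $X$ has Property~(H).
\item $X$ has rational Property~(H).
\item $X$ does not weakly contain expanders.
\item For all $D,h>0$ there is $C<\infty$ such that $\E_v\norm{a_v-\bar a}^2\le C\cE(a)$ for every $(D,h)$-expander $G$ and every $a:G\to X$.
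\end{enumerate}
In this case $\psi$ can be chosen to be defined and $1/2$-H\"older on all of $S_X$.
\end{theoremA}

\begin{theoremA}\label{thm:B}
A separable metric space coarsely embeds into a Banach space with Property~(H) if and only if it does not weakly contain expanders.
\end{theoremA}

Theorem~\ref{thm:A} contains the theorem of \cite{CWZ}, and it is strictly stronger: we obtain a space with Property~(H) whose sphere does not uniformly embed into a Hilbert space. Theorem~\ref{thm:B} gives the exact range of the Kasparov--Yu theorem. Together they prove the strong Novikov conjecture with coefficients for all countable groups that do not weakly contain expanders.

The implication (ii)$\Rightarrow$(iii) is essentially that of \cite{CCW,BGLMPS}; the main point is its converse. The absence of expanders provides no single embedding. It provides, for each probability measure, a random partition adapted to that measure. We therefore make the measure a variable, constrain it by a fixed-point equation, and obtain a map of degree $\pm1$ on a product. To pass from the product to a paving we follow the plan of \cite{CWZ}, which uses a Gaussian map, Dvoretzky's theorem and disjoint caps. We give complete proofs of these steps in the form needed here. For Theorem~\ref{thm:B} we use the same partitions, together with a norm built from a quadratic form on $\ell_1(M)$ that is almost, but not exactly, positive.

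Section~\ref{sec:partitions} produces the partitions, and Section~\ref{sec:finite} turns them into finite-dimensional degree maps. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Sections~\ref{sec:compatibility} and~\ref{sec:metric}. The applications are in Section~\ref{sec:applications}.

\section{Random partitions in the absence of expanders}\label{sec:partitions}

In this section, $M$ is a metric space that does not weakly contain expanders. For a partition $\cP$ of a finite set, $\cP(x)$ denotes the cell containing $x$.

\begin{proposition}\label{prop:partition}
For $r>0$ and $0<\kappa<1$ there is $R=R(r,\kappa)>0$ with the following property. For every finite set $N\subset M$ and every probability measure $\mu$ on $N$, there is a random partition $\cP$ of $N$ such that
\begin{equation}\label{eq:near}
\PP\bigl(\cP(x)\ne\cP(y)\bigr)\le\kappa\qquad\text{whenever }d(x,y)\le r,
\end{equation}
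and, with probability one,
\begin{equation}\label{eq:far}
(\mu\times\mu)\{(x,y):\cP(x)=\cP(y),\ d(x,y)>R\}\le\kappa .
\end{equation}
\end{proposition}

Partitions of this kind were derived from nonlinear spectral gaps in \cite{ANNRW}, also by minimax and repeated sparse cuts. Related duality arguments appear in \cite{Ostrovskii,Tessera}.

\subsection{Poincar\'e inequalities and concentration}

We recall some standard facts; see \cite{HLW}. There are absolute constants $D_0,h_0>0$ such that $(D_0,h_0)$-expanders exist on every number of vertices. A real function $a$ on a $(D,h)$-expander satisfies
\[
\E_v\abs{a_v-\bar a}^2\le\frac{2D}{h^2}\cE(a),\qquad
\E_v\abs{a_v-\bar a}\le\frac2{h\abs G}\sum_{\text{edges }\{v,w\}}\abs{a_v-a_w}.
\]
Put $K=K(D,h)=4D/h^2$. Then
\begin{equation}\label{eq:poincare}
\E_v\norm{a_v-\bar a}^2\le K\cE(a)\qquad\text{for $a$ with values in a Hilbert space or in $\ell_1$.}
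\end{equation}
In the Hilbert case, sum the first inequality over the coordinates. In the $\ell_1$ case, let $t_v=\norm{a_v-\bar a}_1$. The first inequality bounds the variance of $t$ by $K\cE(a)/2$. The second, summed over the coordinates, and Cauchy--Schwarz bound $\bar t^{\,2}$ by $K\cE(a)/2$.

The first lemma transfers the hypothesis on $M$ to weighted graphs by the usual replacement product.

\begin{lemma}\label{lem:weighted}
For $r,\lambda,\varepsilon>0$ there is $R_1$ with the following property. Let $C\subset M$ be finite, and let $m>0$ and $\pi\ge0$ be rational weights on $C$ and $C\times C$. Suppose that $\pi$ is symmetric and supported on pairs at distance at most $r$, that $\sum_y\pi(x,y)\le m(x)$, and that
\begin{equation}\label{eq:conductance}
\pi\bigl(A\times(C\setminus A)\bigr)\ge\lambda\min\{m(A),m(C\setminus A)\}\qquad(A\subset C).
\end{equation}
Then $m(C\setminus B(y,R_1))\le\varepsilon m(C)$ for some $y\in M$.
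\end{lemma}

\begin{proof}
We may assume that all weights are integers. Replace each $x\in C$ by a cloud of $m(x)$ vertices carrying a $(D_0,h_0)$-expander. Add a matching with $\pi(x,y)$ edges between the clouds of any two distinct points $x,y$. The resulting graph $G$ has degrees at most $D=D_0+1$.

Let $S\subset G$, and let $e(S)$ be the number of edges leaving $S$. Let $S'$ be the union of the clouds that lie more than half in $S$, and put $t=\abs{S\triangle S'}$. The edges inside the clouds give $e(S)\ge h_0t$. The matching and \eqref{eq:conductance} give
\[
e(S)\ge\lambda\min\{\abs{S'},\abs{G\setminus S'}\}-t\ge\lambda\min\{\abs S,\abs{G\setminus S}\}-(1+\lambda)t .
\]
Hence $G$ is a $(D,h)$-expander, with $h$ depending only on $\lambda$.

The projection $f:G\to C$ sends counting measure to $m$, and adjacent vertices to points at distance at most $r$. There are $R_0,\varepsilon_0>0$, depending only on $M$, $r$ and $\lambda$, such that $\abs{f^{-1}(B(y,R_0))}\ge\varepsilon_0\abs G$ for some $y$. Otherwise, the choices $R_0=n$ and $\varepsilon_0=1/n$ would produce a sequence as in Definition~\ref{def:weak}. By \eqref{eq:poincare}, the function $v\mapsto d(f(v),y)$ has variance at most $KDr^2$. Its mean is therefore at most $R_0+(KDr^2/\varepsilon_0)^{1/2}$, and Markov's inequality completes the proof.
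\end{proof}

\subsection{Construction of the partitions}

\begin{proof}[Proof of Proposition~\ref{prop:partition}]
Put $\varepsilon=\kappa/18$, $\ell=1+\log_2(3/\varepsilon)$ and $\lambda=\kappa/(6\ell)$. Let $R=2R_1$, with $R_1$ from Lemma~\ref{lem:weighted}.

Let $\pi$ be a probability measure on $\{(x,y)\in N^2:d(x,y)\le r\}$. By the minimax theorem, it suffices to find one partition that satisfies \eqref{eq:far} and separates a set of pairs of $\pi$-measure at most $\kappa$. We may take $\pi$ symmetric and, since there are finitely many partitions, rational. Choose positive rational weights $m(x)\ge\mu(x)+\sum_y\pi(x,y)$ with $m(N)\le3$.

Start with the single cell $N$. As long as some cell $C$ has $m(C)>\varepsilon$ and contains a set $A$ violating \eqref{eq:conductance}, split it into $A$ and $C\setminus A$. The newly separated pairs have $\pi$-measure at most $2\lambda$ times the weight of the lighter part. Each time a point lies in the lighter part, the weight of its cell is at least halved, so this happens at most $\ell$ times. The final partition thus separates pairs of total measure at most $6\lambda\ell=\kappa$.

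A final cell $C$ either has $m(C)\le\varepsilon$ or satisfies the hypotheses of Lemma~\ref{lem:weighted}. In both cases,
\[
(m\times m)\{(x,y)\in C^2:d(x,y)>R\}\le6\varepsilon\,m(C).
\]
Summing over the cells and using $\mu\le m$ gives \eqref{eq:far}.
\end{proof}

For Banach spaces, the partitions give the Poincar\'e inequality in Theorem~\ref{thm:A}.

\begin{lemma}\label{lem:gap}
Conditions \textnormal{(iii)} and \textnormal{(iv)} of Theorem~\ref{thm:A} are equivalent.
\end{lemma}

\begin{proof}
If (iv) holds and adjacent vertices have images at distance at most $r$, then half of the vertices are mapped into $B(\bar a,r\sqrt{2CD})$. This gives (iii).

Assume (iii), and normalize $\cE(a)=1$. Choose $r$ and $\kappa\le1/8$ with $r^{-2}+\kappa D<h/2$. Apply Proposition~\ref{prop:partition} to the distribution $\mu$ of $a$. At most $r^{-2}\abs G$ edges have images longer than $r$. Hence some partition satisfying \eqref{eq:far} cuts fewer than $h\abs G/2$ edges. By expansion, one of its cells has $\mu$-measure greater than $1/2$. Then \eqref{eq:far} gives $(\mu\times\mu)\{\norm{x-y}\le R\}\ge1/8$, so $\mu(B(y,R))\ge1/8$ for some $y$. The function $t_v=\norm{a_v-y}$ has variance at most $K$, so $\bar t\le R+\sqrt{8K}$. Therefore
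\[
\E_v\norm{a_v-\bar a}^2\le4\E_vt_v^2\le4K+4(R+\sqrt{8K})^2.\qedhere
\]
\end{proof}

\section{Finite-dimensional degree maps from random partitions}\label{sec:finite}

In this section, $X$ is an infinite-dimensional Banach space that does not weakly contain expanders. Let $\Omega$ be a compact subset of a finite-dimensional space, and let $\Theta$ map it continuously into a space of the same dimension. For $y\notin\Theta(\partial\Omega)$, we write $\deg(\Theta,\Omega,y)$ for the Brouwer degree of $\Theta$ on the interior of $\Omega$.

We shall use Minty's theorem \cite{Minty}: a $1/2$-H\"older map from a subset of a metric space into a Hilbert space extends to the whole metric space with the same constant.

\begin{proposition}\label{prop:finite}
There is $L\ge1$, depending only on $X$, with the following property. Every nonzero finite-dimensional subspace $E\subset X$ lies in a finite-dimensional subspace $Y\subset X$ for which there are a compact set $\Omega\subset B_Y$ and a map $\Theta:\Omega\to\ell_2^{\dim Y}$ with
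\[
\abs{\Theta(y)-\Theta(y')}\le L\norm{y-y'}^{1/2},\qquad
\abs\Theta\ge1\text{ on }\partial\Omega,\qquad
\deg(\Theta,\Omega,0)=\pm1 .
\]
\end{proposition}

Fix $E$, put $d=\dim E$, and fix a linear isomorphism $T:E\to\ell_2^d$.

\subsection{Hilbert maps adapted to a measure}

For a finite set $N\subset B_E$, let $\Delta\subset\ell_2(N)$ be the simplex of probability measures on $N$. The barycenter of $\mu\in\Delta$ is $b(\mu)=\sum_y\mu(y)y$.

\begin{lemma}\label{lem:adapted}
There are a finite set $N\subset B_E$, an integer $k$ and maps $f_\mu:B_E\to\ell_2^k$, $\mu\in\Delta$, with the following properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Each $f_\mu$ is $1/2$-H\"older with a constant $L_0$ depending only on $X$. Moreover, $f_\mu(x)$ is Lipschitz in $\mu$, with a constant that may depend on $E$ but not on $x$.
\item For every $x\in B_E$ there is $y\in N$ such that $\abs{f_\mu(x)-f_\mu(y)}\le1/100$ for all $\mu$.
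\item With $\bar f_\mu=\sum_y\mu(y)f_\mu(y)$, we have
\[
\norm{x-b(\mu)}\le5\abs{f_\mu(x)-\bar f_\mu}+\tfrac18\qquad(x\in B_E,\ \mu\in\Delta).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\kappa=10^{-6}$ and $\rho=\min\{1/200,\,1/(10R(3,\kappa))\}$. Let $N$ be a maximal $\rho$-separated subset of $B_E$, and let $(\mu_i)$ be a finite $\kappa$-net of $\Delta$ in the $\ell_1$-norm. Apply Proposition~\ref{prop:partition} to $\rho^{-1}N$ and each $\mu_i$. We obtain random partitions $\cP_i$ of $N$ that separate points at distance at most $3\rho$ with probability at most $\kappa$, and that satisfy \eqref{eq:far} for $\mu_i$ with $1/10$ in place of $R$.

For $y\in N$, let $g_i(y)$ be the vector indexed by the pairs $(\cP,C)$, $C\in\cP$, with coordinates $\PP(\cP_i=\cP)^{1/2}\one_C(y)$. Then
\[
\ip{g_i(y),g_i(y')}=\PP\bigl(\cP_i(y)=\cP_i(y')\bigr).
\]
Distinct points $y,y'\in N$ are joined in $N$ by at most $2\norm{y-y'}/\rho$ steps of length at most $3\rho$: subdivide the segment between them and take nearest points of $N$. Hence
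\begin{equation}\label{eq:g-holder}
\abs{g_i(y)-g_i(y')}^2\le4\kappa\norm{y-y'}/\rho .
\end{equation}
Extend $g_i$ to $B_E$ by Minty's theorem, keeping \eqref{eq:g-holder}.

Normalize the functions $(2\kappa-\norm{\mu-\mu_i}_1)_+$ to obtain Lipschitz functions $\chi_i$ on $\Delta$ with $\sum_i\chi_i^2=1$. Define
\[
g_\mu(x)=\bigl(\chi_i(\mu)g_i(x)\bigr)_i,\qquad f_\mu(x)=\bigl(g_\mu(x),\norm{x-b(\mu)}\bigr).
\]
The map $g_\mu$ satisfies \eqref{eq:g-holder}, and (i) follows. If $y\in N$ is nearest to $x$, then $\abs{g_\mu(x)-g_\mu(y)}\le2\sqrt\kappa$. Since $2\sqrt\kappa+\rho\le1/100$, this gives (ii). It also gives $\abs{g_\mu(x)}\ge1-2\sqrt\kappa$, because $\abs{g_\mu(y)}=1$.

For (iii), put $t=\abs{f_\mu(x)-\bar f_\mu}$, $\bar g=\sum_y\mu(y)g_\mu(y)$ and $p=(\mu\times\mu)\{\norm{y-y'}>1/10\}$. Then $\abs{\bar g}\ge1-2\sqrt\kappa-t$. When $\chi_i(\mu)\ne0$, we have $\norm{\mu\times\mu-\mu_i\times\mu_i}_1\le4\kappa$. Expanding $\abs{\bar g}^2$ and using \eqref{eq:far}, we get $\abs{\bar g}^2\le1-p+5\kappa$. Thus
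\[
p\le2(1-\abs{\bar g})+5\kappa\le2t+4\sqrt\kappa+5\kappa .
\]
The last coordinate of $f_\mu$ now gives
\[
\norm{x-b(\mu)}\le t+\sum_{y,y'}\mu(y)\mu(y')\norm{y-y'}\le t+\tfrac1{10}+2p\le5t+\tfrac18 .\qedhere
\]
\end{proof}

\subsection{Degree from a fixed-point equation}

We now treat $\mu$ as a variable. We add an equation which forces $\bar f_\mu$ to be the point of the convex hull of $f_\mu(N)$ nearest to a given vector.

\begin{lemma}\label{lem:product}
There are a finite-dimensional Hilbert space $Z$, a radius $R>0$ and a homotopy
\[
F^s=(F_1^s,F_2^s):\Omega_0=B_E\times RB_Z\longrightarrow\ell_2^d\oplus Z,\qquad0\le s\le1,
\]
without zeros on $\partial\Omega_0$, such that $F^1(x,z)=(Tx,z)$, $\abs{F^0}\ge1/20$ on $\partial\Omega_0$, and
\begin{equation}\label{eq:F}
\abs{F^0(x,z)-F^0(x',z')}\le L_0\norm{x-x'}^{1/2}+\abs{z-z'}.
\end{equation}
\end{lemma}

\begin{proof}
Let $Z=\ell_2^k\oplus\ell_2(N)$, and let $\Pi:\ell_2(N)\to\Delta$ be the nearest-point projection. For $z=(u,\nu)\in Z$, put
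\[
\mu=\Pi\nu,\qquad\xi=\bigl(\ip{u-\bar f_\mu,f_\mu(y)}\bigr)_{y\in N},\qquad\Sigma(z)=\Pi(\mu+\xi).
\]
We claim that, for $x\in B_E$,
\begin{equation}\label{eq:decode}
\nu=\Sigma(z)\ \text{ and }\ \abs{u-f_\mu(x)}\le\tfrac1{20}\quad\Longrightarrow\quad\norm{x-b(\mu)}\le\tfrac12 .
\end{equation}
Indeed, $\nu=\Sigma(z)$ implies $\nu=\mu=\Pi(\mu+\xi)$. For every $y\in N$, the variational inequality for $\Pi$ gives
\[
\ip{u-\bar f_\mu,f_\mu(y)-\bar f_\mu}=\ip{\xi,\one_y-\mu}\le0,
\]
and hence $\abs{f_\mu(y)-\bar f_\mu}\le\abs{f_\mu(y)-u}$. Taking $y$ from Lemma~\ref{lem:adapted}(ii), we obtain $\abs{f_\mu(x)-\bar f_\mu}\le7/100$. Lemma~\ref{lem:adapted}(iii) proves the claim.

For $\Lambda\ge1$, define $F=(F_1,F_2)$ on $B_E\times Z$ by
\[
F_1(x,z)=\Lambda Tb(\mu),\qquad F_2(x,z)=\bigl(u-f_\mu(x),\ \Lambda(\nu-\Sigma(z))\bigr).
\]
For $\Lambda$ large, $\abs F\ge1/20$ on $S_E\times Z$. Otherwise, take $\Lambda_j\to\infty$ and points $(x_j,z_j)$ at which this fails. The $z_j$ are bounded, since $f_\mu(x)$ and $\Sigma$ are bounded. A limit point satisfies the hypotheses of \eqref{eq:decode} with $\norm x=1$ and $b(\mu)=0$, which is impossible. Fix such a $\Lambda$, and then choose $R$ so large that $\ip{F_2(x,z),z}\ge\abs z$ whenever $\abs z=R$. Then $\abs F\ge1/20$ on $\partial\Omega_0$.

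First deform $F_1$ linearly to $Tx$, keeping $F_2$ fixed. If $(x,z)\in\partial\Omega_0$ and $F_2(x,z)=0$, then $x\in S_E$ and $\norm{x-b(\mu)}\le1/2$. A norming functional for $x$ is positive on the segment from $\Lambda b(\mu)$ to $x$, so no zero occurs on $\partial\Omega_0$. Next deform $F_2$ linearly to $z$. Again no zero occurs, because $Tx\ne0$ on $S_E$ and $\ip{F_2,z}>0$ for $\abs z=R$.

On $\Omega_0$, the map $F$ is $1/2$-H\"older in $x$ with constant $L_0$, and Lipschitz in $z$ with some constant $\Lambda'\ge1$. Replace $z$ by $z/\Lambda'$ and $R$ by $\Lambda'R$ throughout. Then \eqref{eq:F} holds. The homotopy now ends at $(Tx,z/\Lambda')$, and we continue it linearly to $(Tx,z)$.
\end{proof}

\subsection{Removal of the radius}

The radius $R$ depends on $E$. As in \cite{CWZ}, we remove this dependence by means of the Gaussian map. Let $\gamma$ be the standard Gaussian measure on $Z$, let $\cH=L_2(\gamma;\R^2)$, and put $\phi(z)=(\cos\ip{\cdot,z},\sin\ip{\cdot,z})\in S_\cH$. This map is smooth and $1$-Lipschitz, and
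\begin{equation}\label{eq:gaussian}
\abs{\phi(z)-\phi(z')}^2=2\bigl(1-e^{-\abs{z-z'}^2/2}\bigr),\qquad\abs{D^2\phi(z)(v,v)}=\sqrt3\,\abs v^2 .
\end{equation}
The next lemma is the usual estimate for a set of positive reach \cite{Federer}.

\begin{lemma}\label{lem:reach}
Let $\mathcal U=\{w\in\cH:\dist(w,\phi(Z))\le1/8\}$. For each $w\in\mathcal U$, there is a unique $\zeta(w)\in Z$ minimizing $\abs{w-\phi(z)}$. If $w,w'\in\mathcal U$ and $\abs{w-w'}\le1/8$, then
\[
\abs{\zeta(w)-\zeta(w')}\le2\abs{w-w'}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:gaussian}, the set $\{z:\abs{w-\phi(z)}\le1/4\}$ is bounded, so a minimizer exists. Let $z,z'$ be minimizers for $w,w'$, and put $s=\abs{z-z'}$. Since $\abs{\phi(z)-\phi(z')}\le3/8$, we have $s\le1$, and hence $\abs{\phi(z)-\phi(z')}^2\ge3s^2/4$. The vector $w-\phi(z)$ is orthogonal to the range of $D\phi(z)$. Taylor's formula therefore gives
\[
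\abs{\ip{w-\phi(z),\phi(z)-\phi(z')}}\le s^2/8,
\]
and the same bound holds with $w'-\phi(z')$ in place of $w-\phi(z)$. Consequently,
\[
s\abs{w-w'}\ge\ip{w-w',\phi(z)-\phi(z')}\ge\tfrac34s^2-\tfrac14s^2 .
\]
This proves the estimate, and the case $w=w'$ gives uniqueness.
\end{proof}

\begin{lemma}\label{lem:radius}
There are a finite-dimensional Hilbert space $\cH_0$, a compact set $\Omega_1\subset B_E\times\frac98B_{\cH_0}$ and a map $\Theta_1:\Omega_1\to\ell_2^d\oplus\cH_0$ such that $\abs{\Theta_1}\ge1/80$ on $\partial\Omega_1$, $\deg(\Theta_1,\Omega_1,0)=\pm1$, and
\begin{equation}\label{eq:Theta}
\abs{\Theta_1(x,w)-\Theta_1(x',w')}\le2L_0\norm{x-x'}^{1/2}+16\abs{w-w'}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha>0$ be the minimum of $\abs{F^s}$ over $[0,1]\times\partial\Omega_0$, and put $\eta=\min\{1/80,\alpha/4\}$. The vectors $\phi(z-F_2^s(x,z))$, for $(s,x,z)\in[0,1]\times\Omega_0$, form a compact subset of $\cH$. Choose a finite-dimensional subspace $\cH_0\ni\phi(0)$ whose orthogonal projection $P$ moves each of them by at most $\eta$. Put
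\[
\Omega_1=B_E\times\{w\in\cH_0\cap\mathcal U:\abs{\zeta(w)}\le R\}.
\]
For $(x,w)\in\Omega_1$, write $z=\zeta(w)$ and define
\[
\Xi^s(x,w)=\Bigl(F_1^s(x,z),\ w-P\phi\bigl(z-F_2^s(x,z)\bigr)\Bigr).
\]
Let $\widetilde\Xi^s$ be given by the same formula without $P$, so that $\abs{\Xi^s-\widetilde\Xi^s}\le\eta$.

Suppose that $(x,w)\in\partial\Omega_1$ and $\abs{\widetilde\Xi^s(x,w)}<1/8$. Then $\dist(w,\phi(Z))<1/8$, so $\norm x=1$ or $\abs z=R$; that is, $(x,z)\in\partial\Omega_0$. Apply Lemma~\ref{lem:reach} to $w$ and $w'=\phi(z-F_2^s(x,z))$. It gives $\abs{F_2^s(x,z)}\le2\abs{w-w'}$, and hence $\abs{F^s(x,z)}\le2\abs{\widetilde\Xi^s(x,w)}$. It follows that, on $\partial\Omega_1$,
\[
\abs{\Xi^s}\ge\min\{1/8,\alpha/2\}-\eta>0,\qquad\abs{\Xi^0}\ge1/40-\eta\ge1/80 .
\]
The map $\Xi^1(x,w)=(Tx,w-\phi(0))$ is an affine isomorphism whose zero is interior to $\Omega_1$. Homotopy invariance gives $\deg(\Xi^0,\Omega_1,0)=\pm1$.

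Let $\Theta_1$ be $\Xi^0$ followed by the radial retraction onto the unit ball. This preserves the degree and the lower bound. If $\abs{w-w'}\le1/8$, then \eqref{eq:F} and Lemma~\ref{lem:reach} give \eqref{eq:Theta}, even with $7$ in place of $16$. If $\abs{w-w'}>1/8$, then \eqref{eq:Theta} holds because $\abs{\Theta_1}\le1$.
\end{proof}

\subsection{Realization inside $X$}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Choose finitely many $\xi_i\in S_{X^*}$ with $\norm x\le2\max_i\abs{\xi_i(x)}$ on $E$. By Dvoretzky's theorem \cite{Dvoretzky}, there is a linear map $U:\cH_0\to\bigcap_i\ker\xi_i$ with $\abs w\le\norm{Uw}\le2\abs w$. Then
\[
\norm x\le2\norm{x+Uw},\qquad\abs w\le3\norm{x+Uw}\qquad(x\in E,\ w\in\cH_0).
\]
Let $Y=E+U\cH_0$. The isomorphism $(x,w)\mapsto(x+Uw)/4$ carries $\Omega_1$ onto a compact set $\Omega\subset B_Y$. Transport $80\,\Theta_1$ to $\Omega$ by this isomorphism. By \eqref{eq:Theta}, the resulting map $\Theta$ is $1/2$-H\"older with a constant depending only on $L_0$.
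\end{proof}

\section{Compatibility and proof of Theorem~A}\label{sec:compatibility}

The maps of Proposition~\ref{prop:finite} for different subspaces are unrelated. We place them on disjoint caps of $S_X$, following the idea of \cite[Section~3]{CWZ}.

\begin{proposition}\label{prop:compatibility}
Let $X$ be a separable infinite-dimensional Banach space satisfying the conclusion of Proposition~\ref{prop:finite}. Then $X$ has Property~(H), with a map $\psi$ that is defined and $1/2$-H\"older on $S_X$.
\end{proposition}

\subsection{Extension to the whole space}

Let $(e_j)_{j\ge0}$ be the standard basis of $\ell_2$, and identify $\ell_2^d$ with $\spn\{e_1,\ldots,e_d\}$. Define $c:e_0^\perp\to S_{\ell_2}$ by $c(0)=e_0$,
\[
c(u)=\cos(\pi\abs u)e_0+\sin(\pi\abs u)\frac u{\abs u}\quad(0<\abs u\le1),\qquad c(u)=-e_0\quad(\abs u\ge1).
\]
This map is Lipschitz. It sends the open unit ball of $\ell_2^d$ homeomorphically onto the complement of $-e_0$ in the sphere of $\spn\{e_0,\ldots,e_d\}$.

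\begin{lemma}\label{lem:bump}
Let $Y,\Omega,\Theta$ be as in Proposition~\ref{prop:finite}. Put $d=\dim Y$ and $A=\{y\in\Omega:\abs{\Theta(y)}\le1/2\}$. There is a map $\beta$ from $X$ to the unit sphere of $\spn\{e_0,\ldots,e_{d+1}\}$, $1/2$-H\"older with a constant depending only on $L$, such that
\[
\beta=c\circ(2\Theta)\ \text{ on }A,\qquad\beta=-e_0\ \text{ on }(Y\setminus A)\cup\{y\in X:\norm y\ge2\}.
\]
\end{lemma}

\begin{proof}
The set $A$ is nonempty, since $\Theta$ has nonzero degree. Extend $\Theta$ to $\widetilde\Theta:X\to\ell_2^d$ by Minty's theorem, and set
\[
\beta(y)=c\bigl(2\widetilde\Theta(y)+4L^2\dist(y,A)\,e_{d+1}\bigr).
\]
The H\"older estimate follows because $c$ is bounded and Lipschitz. The formula on $A$ is clear, and $\beta=-e_0$ on $\Omega\setminus A$ because $\abs{2\Theta}>1$ there. If $y\in Y\setminus\Omega$, every segment from $y$ to $A$ meets $\partial\Omega$, where $\abs\Theta\ge1$. Hence $L\dist(y,A)^{1/2}\ge1/2$, and $\beta(y)=-e_0$. Finally, $\norm y\ge2$ implies $\dist(y,A)\ge1$, so $\beta(y)=-e_0$.
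\end{proof}

\subsection{Pasting and computation of the degrees}

\begin{proof}[Proof of Proposition~\ref{prop:compatibility}]
Let $(x_n)$ be dense in $X$, and put $V_0=\{0\}$. Given $V_{n-1}$, choose $Y_n,\Omega_n,\Theta_n$ as in Proposition~\ref{prop:finite}, with $x_n\in Y_n$ and $V_{n-1}\subsetneq Y_n$. Let $\beta_n$ be given by Lemma~\ref{lem:bump}, and let $V_n\supset Y_n$ have one more dimension. Put $d_n=\dim Y_n$ and $H_n=\spn\{e_0,\ldots,e_{d_n}\}$. Then $(V_n)$ and $(H_n)$ are pavings with equal dimensions, and $d_n\ge d_{n-1}+2$ for $n\ge2$.

By Hahn--Banach, choose $\varphi_n\in S_{X^*}$ vanishing on $Y_n$ and $v_n\in S_{V_n}$ with $\varphi_n(v_n)=1$. Since $\norm{v_n-v_j}\ge1$ for $j<n$, the caps
\[
C_n=\{x\in S_X:\norm{x-v_n}<1/2\}
\]
are disjoint. On $C_n$ we have $\varphi_n>1/2$. For $x\in S_X$ with $\varphi_n(x)>0$, put
\[
\theta_n(x)=16\Bigl(\frac x{\varphi_n(x)}-v_n\Bigr).
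\]
This map is $96$-Lipschitz on $C_n$, and it sends $\{x\in S_{V_n}:\varphi_n(x)>0\}$ homeomorphically onto $Y_n$. Since $x$ is the normalization of $v_n+\theta_n(x)/16$, we have $\norm{x-v_n}\le\norm{\theta_n(x)}/8$. Define
\[
\psi(x)=\begin{cases}\beta_n(\theta_n(x)),&x\in C_n,\\-e_0,&x\in S_X\setminus\bigcup_nC_n.\end{cases}
\]

If $\psi(x)\ne-e_0$, then $\norm{x-v_n}<1/4$ for some $n$. Thus two points at distance less than $1/4$ either both have image $-e_0$ or lie in a common cap. Hence $\psi$ is $1/2$-H\"older.

Fix $m$. The caps $C_n$ with $n>m$ miss $V_m$, since $\varphi_n$ vanishes on $V_m$. The caps with $n<m$ are mapped into $\spn\{e_0,\ldots,e_{d_m-1}\}$. By Lemma~\ref{lem:bump}, $C_m\cap V_m$ is mapped into $H_m$. Hence $\psi(S_{V_m})\subset S_{H_m}$.

We compute the degree at the point $e_{d_m}=c(e_{d_m}/2)$. All its preimages in $S_{V_m}$ lie in $C_m$, and they correspond under $\theta_m$ to $\Theta_m^{-1}(e_{d_m}/4)$. The set $O=\{y\in\Omega_m:\abs{\Theta_m(y)}<1/2\}$ is open in $Y_m$, and $\psi=c\circ(2\Theta_m)\circ\theta_m$ on $\theta_m^{-1}(O)$. By excision, and because $\abs{\Theta_m}\ge1$ on $\partial\Omega_m$,
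\[
\deg(\psi|_{S_{V_m}})=\pm\deg(\Theta_m,\Omega_m,e_{d_m}/4)=\pm\deg(\Theta_m,\Omega_m,0)=\pm1 .
\]
The sign does not depend on the maps $\Theta_n$ with $n\ne m$. Composing $\Theta_m$ with a reflection when necessary, we make it positive for every $m$.
\end{proof}

\subsection{End of the proof}

If $u$ is a bounded uniformly continuous map from the sphere of a normed space into a normed space, then
\begin{equation}\label{eq:cone}
\widehat u(x)=\min\{1,\norm x\}\,u(x/\norm x),\qquad\widehat u(0)=0,
\end{equation}
is uniformly continuous on the whole space.

\begin{proof}[Proof of Theorem~A]
Propositions~\ref{prop:finite} and~\ref{prop:compatibility} give (iii)$\Rightarrow$(i) and the H\"older assertion. The implication (i)$\Rightarrow$(ii) is trivial, and (iii)$\Leftrightarrow$(iv) is Lemma~\ref{lem:gap}.

For (ii)$\Rightarrow$(iii) we use the centering argument of \cite{CCW,BGLMPS}. Let $(V_m)$, $(H_m)$ and $\psi$ witness (ii), and suppose that $f_n:G_n\to X$ are as in Definition~\ref{def:weak}. After a small perturbation, each $f_n$ takes values in some $V_m$. Choose $R$ so large that $\Psi(x)=\widehat\psi(x/R)$ satisfies
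\[
\abs{\Psi(x)-\Psi(x')}^2\le\frac1{2KD}\qquad\text{whenever }\norm{x-x'}\le r .
\]
Consider the map $y\mapsto\E_v\Psi(y-f_n(v))$ from $V_m$ to $H_m$. On a large sphere it is uniformly close to $\psi(y/\norm y)$, which has nonzero degree. It therefore has a zero $y$. By \eqref{eq:poincare}, $\E_v\abs{\Psi(y-f_n(v))}^2\le1/2$. Since $\abs{\Psi(x)}=1$ for $\norm x\ge R$, at least half of the vertices of $G_n$ are mapped into $B(y,R)$. This contradicts Definition~\ref{def:weak} for large $n$.
\end{proof}

\section{Metric spaces and proof of Theorem~B}\label{sec:metric}

The following proposition constructs, at one scale, a Banach space adapted to a given metric space. Its Poincar\'e constant does not depend on the scale.

\begin{proposition}\label{prop:space}
Let $M$ be a nonempty countable metric space that does not weakly contain expanders, and let $0<\delta<1$ and $r>0$. There are a separable Banach space $Y$, a number $R$ and a map $\iota:M\to S_Y$ such that
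\begin{equation}\label{eq:iota}
\norm{\iota(x)-\iota(y)}\le4\delta\ \text{ if }d(x,y)\le r,\qquad\norm{\iota(x)-\iota(y)}\ge1\ \text{ if }d(x,y)>R .
\end{equation}
Moreover, every map $a$ from a $(D,h)$-expander to $Y$ satisfies
\begin{equation}\label{eq:Y-poincare}
\E_v\norm{a_v-\bar a}^2\le1200\,K(D,h)\,\cE(a).
\end{equation}
\end{proposition}

The space $Y$ will be a completion of the space $c_{00}(M)$ of finitely supported real functions on $M$. We write $\tau^C$ for the restriction of $\tau\in c_{00}(M)$ to a set $C$, extended by zero.

\subsection{An almost positive quadratic form}

Fix an integer $n\ge1+16\delta^{-2}$ and put $J=n^3$. For $r>0$, let
\[
k_r(x,y)=\frac1J\,\#\{1\le j\le J:d(x,y)\le2^jr\},\qquad Q_r(\tau)=\sum_{x,y}\tau(x)\tau(y)k_r(x,y).
\]
Thus $0\le k_r\le1$, with $k_r(x,y)=1$ if $d(x,y)\le r$ and $k_r(x,y)=0$ if $d(x,y)>2^Jr$. The next two lemmas hold in every metric space. The first is proved by Maurey's sampling method.

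\begin{lemma}\label{lem:positive}
We have $Q_r(\tau)\ge-\frac18\delta^2\norm\tau_1^2$ for all $\tau\in c_{00}(M)$.
\end{lemma}

\begin{proof}
Let $\norm\tau_1=1$. Choose independent points $x_1,\ldots,x_n$ with distribution $(\abs{\tau(x)})_{x\in M}$, and let $s_i$ be the sign of $\tau(x_i)$. For all but at most $n^2/2$ values of $j$, no distance $d(x_i,x_l)$ lies in $(2^jr,2^{j+1}r]$. For such $j$, the condition $d(x_i,x_l)\le2^jr$ is an equivalence relation on the indices. The sum of $s_is_l$ over related pairs is then a sum of squares. For the other $j$, this sum is at least $-n^2$. Hence
\[
\sum_{i,l}s_is_lk_r(x_i,x_l)\ge-\frac{n^4}{2J}\ge-n .
\]
The expectation of the left side is $n+n(n-1)Q_r(\tau)$. Therefore $Q_r(\tau)\ge-2/(n-1)\ge-\delta^2/8$.
\end{proof}

\begin{lemma}\label{lem:norm}
There is a norm $\norm\cdot_{(r)}$ on $c_{00}(M)$ such that
\begin{equation}\label{eq:norm}
Q_r(\tau)+\tfrac12\delta^2\norm\tau_1^2\le\norm\tau_{(r)}^2\le Q_r(\tau)+\delta^2\norm\tau_1^2,
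\qquad\delta^2\norm\tau_1^2\le\tfrac83\norm\tau_{(r)}^2 .
\end{equation}
Let $\cP$ be a random partition of a finite set $N$ that separates any two points at distance at most $2^Jr$ with probability at most $\delta^2$. Then, for $\tau$ supported in $N$,
\begin{equation}\label{eq:additive}
\norm\tau_{(r)}^2-2\delta^2\norm\tau_1^2\le\E_\cP\sum_{C\in\cP}\norm{\tau^C}_{(r)}^2\le5\norm\tau_{(r)}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $q=Q_r+\delta^2\norm\cdot_1^2$. Let $\norm\tau_{(r)}^2$ be the infimum of $\sum_i\lambda_iq(\tau_i)$ over all representations of $\tau$ as a finite convex combination $\sum_i\lambda_i\tau_i$. For such a representation, Lemma~\ref{lem:positive} gives
\[
\sum_i\lambda_iQ_r(\tau_i)=Q_r(\tau)+\sum_i\lambda_iQ_r(\tau_i-\tau)\ge Q_r(\tau)-\tfrac12\delta^2\sum_i\lambda_i\norm{\tau_i}_1^2 ,
\]
because $\sum_i\lambda_i\norm{\tau_i-\tau}_1^2\le4\sum_i\lambda_i\norm{\tau_i}_1^2$. This proves the lower bound in \eqref{eq:norm}. The upper bound is trivial, and the last inequality follows from the lower bound and Lemma~\ref{lem:positive}. The function $\norm\cdot_{(r)}^2$ is convex, even, homogeneous of degree two and positive away from zero. It is therefore the square of a norm.

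Since $k_r$ vanishes at distances greater than $2^Jr$,
\[
\Bigl|Q_r(\tau)-\E_\cP\sum_CQ_r(\tau^C)\Bigr|\le\delta^2\norm\tau_1^2 .
\]
Together with $Q_r(\tau^C)\le\norm{\tau^C}_{(r)}^2$ and \eqref{eq:norm}, this gives the left side of \eqref{eq:additive}. For the right side, use $\sum_C\norm{\tau^C}_1^2\le\norm\tau_1^2$ to bound the expectation by
\[
Q_r(\tau)+2\delta^2\norm\tau_1^2\le\norm\tau_{(r)}^2+\tfrac32\delta^2\norm\tau_1^2\le5\norm\tau_{(r)}^2.\qedhere
\]
\end{proof}

In particular, \eqref{eq:norm} gives $1\le\norm{\one_x}_{(r)}^2\le2$ and
\begin{equation}\label{eq:points}
\norm{\one_x-\one_y}_{(r)}\le2\delta\ \text{ if }d(x,y)\le r,\qquad\norm{\one_x-\one_y}_{(r)}\le3\ \text{ for all }x,y.
\end{equation}

\subsection{The Poincar\'e inequality}

On each cell of a partition, the functions under consideration will be close on average to one line. The next lemma handles this situation in any normed space.

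\begin{lemma}\label{lem:line}
Let $a$ map a $(D,h)$-expander into a normed space, with $\bar a=0$, and let $e$ be a nonzero vector. Then
\[
\E_v\norm{a_v}^2\le10K\cE(a)+8\bigl(\E_v\dist(a_v,\R e)\bigr)^2 .
\]
\end{lemma}

\begin{proof}
Let $e^*$ be a norming functional for $e$, and put $t_v=\dist(a_v,\R e)$. Then $\norm{a_v}\le\abs{e^*(a_v)}+2t_v$. The scalar case of \eqref{eq:poincare} gives $\E_ve^*(a_v)^2\le K\cE(a)$ and $\E_vt_v^2\le K\cE(a)+\bar t^{\,2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:space}]
Choose an integer $m\ge\delta^{-2}$. With $R(\cdot,\cdot)$ from Proposition~\ref{prop:partition}, put
\[
r_1=r,\qquad r_{i+1}=\max\{2^Jr_i,\ R(2^Jr_i,\delta^2)\},\qquad\norm\tau^2=\frac1m\sum_{i=1}^m\norm\tau_{(r_i)}^2 .
\]
Let $Y$ be the completion of $c_{00}(M)$ in this norm, and put $\iota(x)=\one_x/\norm{\one_x}$ and $R=r_{m+1}$. The first estimate in \eqref{eq:iota} follows from \eqref{eq:points}. If $d(x,y)>R$, then $Q_{r_i}(\iota(x)-\iota(y))=\norm{\one_x}^{-2}+\norm{\one_y}^{-2}\ge1$ for every $i\le m$. This gives the second estimate.

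It suffices to prove \eqref{eq:Y-poincare} for a nonzero map $a:G\to c_{00}(M)$ with $\bar a=0$. Let $N$ be the union of the supports of the $a_v$, and put
\[
\mu(x)=\E_v\abs{a_v(x)},\qquad S^2=\E_v\norm{a_v}_1^2 .
\]
Then $\mu(N)\le S$. For each $i$, let $\cP_i$ be the random partition of $N$ given by Proposition~\ref{prop:partition} for the measure $\mu/\mu(N)$ and the parameters $2^Jr_i$ and $\delta^2$. Put
\[
W_i=\E_{\cP_i}(\mu\times\mu)\{(x,y):\cP_i(x)=\cP_i(y),\ d(x,y)>r_i\}.
\]
By \eqref{eq:far}, $W_i\le\delta^2S^2+(\mu\times\mu)\{r_i<d(x,y)\le r_{i+1}\}$. The last sets are disjoint for different $i$, so
\begin{equation}\label{eq:W}
\frac1m\sum_{i=1}^mW_i\le2\delta^2S^2 .
\end{equation}

Fix $i$ and a cell $C$ of $\cP_i$. Choose $y_C\in C$ minimizing $\mu(C\setminus B(y,r_i))$ over $y\in C$, and call the minimum $\varepsilon_C$. Then
\[
\varepsilon_C^2\le\mu(C)\varepsilon_C\le(\mu\times\mu)\{(x,y)\in C^2:d(x,y)>r_i\}.
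\]
By \eqref{eq:points}, in the norm $\norm\cdot_{(r_i)}$,
\[
\E_v\dist(a_v^C,\R\one_{y_C})\le\sum_{x\in C}\mu(x)\norm{\one_x-\one_{y_C}}_{(r_i)}\le2\delta\mu(C)+3\varepsilon_C .
\]
Write $\cE_i$ for $\cE$ computed in this norm. The map $v\mapsto a_v^C$ has mean zero, so Lemma~\ref{lem:line} gives
\[
\E_v\norm{a_v^C}_{(r_i)}^2\le10K\cE_i(a^C)+64\delta^2\mu(C)^2+144\varepsilon_C^2 .
\]
Sum over $C$ and average over $\cP_i$. Apply the left side of \eqref{eq:additive} to each $a_v$, and the right side to each $a_v-a_w$. We obtain
\[
\E_v\norm{a_v}_{(r_i)}^2\le50K\cE_i(a)+66\delta^2S^2+144W_i .
\]
Averaging over $i$ and using \eqref{eq:W} yields
\[
\E_v\norm{a_v}^2\le50K\cE(a)+354\delta^2S^2 .
\]
Finally, the $\ell_1$ case of \eqref{eq:poincare} and the last inequality in \eqref{eq:norm} give $\delta^2S^2\le\frac83K\cE(a)$. This proves \eqref{eq:Y-poincare}.
\end{proof}

\subsection{Construction of the embedding}

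\begin{proof}[Proof of Theorem~B]
Composition with a coarse embedding preserves the conditions in Definition~\ref{def:weak}. Thus necessity follows from Theorem~\ref{thm:A}.

Conversely, suppose that $M$ does not weakly contain expanders. A separable metric space coarsely embeds into any of its dense subsets, so we may assume that $M$ is countable. Let $Y_n,R_n,\iota_n$ be given by Proposition~\ref{prop:space} for $\delta=2^{-n}$ and $r=n$, and put
\[
X=\Bigl(\bigoplus_{n\ge1}Y_n\Bigr)_{\ell_2}.
\]
This space is separable and infinite dimensional. It satisfies \eqref{eq:Y-poincare}, since that inequality can be summed over $n$. By Theorem~\ref{thm:A}, $X$ has Property~(H). Fix $x_0\in M$ and define
\begin{equation}\label{eq:sum}
\Phi(x)=\bigl(\iota_n(x)-\iota_n(x_0)\bigr)_{n\ge1}.
\end{equation}
By \eqref{eq:iota},
\[
\#\{n:R_n<d(x,y)\}\le\norm{\Phi(x)-\Phi(y)}^2\le4d(x,y)+6 .
\]
Hence $\Phi$ is a coarse embedding of $M$ into $X$.
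\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Permanence and embeddings of spheres}

A uniformly continuous map from the sphere of an infinite-dimensional space into a normed space is bounded. Indeed, any two points of the sphere are joined on it by a bounded number of short steps.

\begin{corollary}\label{cor:permanence}
Let $X$ and $Y$ be separable infinite-dimensional Banach spaces, and let $Y$ have Property~(H). Then $X$ has Property~(H) in each of the following cases.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $X$ is finitely representable in $Y$.
\item $X$ coarsely embeds into $Y$.
\item $S_X$ uniformly embeds into $Y$.
\end{enumerate}
\end{corollary}

\begin{proof}
Cases (a) and (b) follow from conditions (iv) and (iii) of Theorem~\ref{thm:A}, respectively. For (c) we adapt an argument of Ozawa \cite{Ozawa}. Let $u:S_X\to Y$ be a uniform embedding, and suppose that $f_n:G_n\to X$ are as in Definition~\ref{def:weak}. Translate them to have mean zero. Then $\rho_n=\E_v\norm{f_n(v)}\to\infty$, while the variance of $\norm{f_n}$ stays bounded by \eqref{eq:poincare}. Thus $g_n=f_n/\rho_n$ satisfies $\E_v(\norm{g_n(v)}-1)^2\to0$.

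With $\widehat u$ as in \eqref{eq:cone}, we have $\cE(\widehat u\circ g_n)\to0$. By condition (iv) for $Y$, the difference between $\widehat u\circ g_n$ and its mean tends to zero in probability. Since $\norm{g_n}\to1$ in probability and $u^{-1}$ is uniformly continuous, there are $x_n\in S_X$ such that $g_n-x_n\to0$ in probability. The second moments are bounded, so the convergence also holds in mean. This is impossible, because $\E_vg_n(v)=0$.
\end{proof}

Case (c) with $Y=\ell_2$ is the main theorem of \cite{CWZ}. Its converse is false.

\begin{corollary}\label{cor:converse}
There is a Banach space with Property~(H) whose unit sphere does not uniformly embed into a Hilbert space.
\end{corollary}

\begin{proof}
The space $\ell_4$ has Property~(H) by the Mazur map \cite{KY}. Hence a countable dense subset $M\subset\ell_4$ does not weakly contain expanders. Let $X$ and $\iota_n:M\to S_{Y_n}\subset S_X$ be as in the proof of Theorem~\ref{thm:B}.

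Suppose that $u$ is a uniform embedding of $S_X$ into a Hilbert space. The maps $u\circ\iota_n$ are uniformly bounded. By \eqref{eq:iota}, they separate points at distance greater than $R_n$ by a fixed positive amount. Along a subsequence $(n_j)$, they send points at distance at most $j$ to points at distance at most $2^{-j}$. Formula \eqref{eq:sum}, applied to these maps, gives a coarse embedding of $M$, and hence of $\ell_4$, into a Hilbert space. Johnson and Randrianarivony \cite{JR} proved that $\ell_4$ has no such embedding.
\end{proof}

\begin{remark}
The norms of Lemma~\ref{lem:norm} have cotype $2$ with an absolute constant, in every metric space. Indeed, $\ell_1$ has cotype $2$ with constant $\sqrt2$, so \eqref{eq:norm} and Lemma~\ref{lem:positive} give, for independent signs $\varepsilon_i$,
\[
\E\Bigl\|\sum_i\varepsilon_i\tau_i\Bigr\|_{(r)}^2\ge\sum_i\Bigl(Q_r(\tau_i)+\tfrac14\delta^2\norm{\tau_i}_1^2\Bigr)\ge\frac17\sum_i\norm{\tau_i}_{(r)}^2 .
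\]
Using these norms in \eqref{eq:sum}, we see that every separable metric space coarsely embeds into a separable Banach space of cotype $2$. For cotype $q>2$, this was proved by a different method by L.~Cheng and C.~Liu \cite{CL}. In particular, cotype $2$ does not imply Property~(H).
\end{remark}

\subsection{The Novikov conjecture}

The theorem of Kasparov and Yu \cite[Theorem~1.2]{KY} states the following. If a countable discrete group $\Gamma$ coarsely embeds into a Banach space with Property~(H), then for every $\Gamma$-$C^*$-algebra $A$ the Baum--Connes assembly map
\[
K_*^\Gamma(\underline E\Gamma;A)\longrightarrow K_*(A\rtimes_r\Gamma)
\]
is injective. This conclusion is the strong Novikov conjecture with coefficients. Theorem~\ref{thm:B} therefore gives the following result.

\begin{corollary}\label{cor:novikov}
Let $\Gamma$ be a countable group with a proper left-invariant metric. If $\Gamma$ does not weakly contain expanders, then it satisfies the strong Novikov conjecture with coefficients.
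\end{corollary}

The hypothesis is strictly weaker than coarse embeddability into a Hilbert space, the case treated in \cite{Yu,STY}. Examples separating the two conditions were constructed by Arzhantseva and Tessera \cite{AT2}. They are extensions of coarsely embeddable groups, and the Novikov conjecture for such extensions was studied by Deng \cite{Deng}. Corollary~\ref{cor:novikov} needs no extension structure. A group whose assembly map is not injective has been announced in \cite{OpenAI}; by Corollary~\ref{cor:novikov}, every such group weakly contains expanders.

\end{document}
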